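\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sel}{\mathrm{Sel}_2}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\W}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\sffamily\bfseries Twists of rank $1$ without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an elliptic curve with full rational $2$-torsion over any number field has infinitely many quadratic twists of rank exactly $1$ as soon as one twist has root number $-1$. For Jacobians of hyperelliptic curves of any genus with all Weierstrass points rational, we obtain twists of rank $1$ from the analogous parity condition and an irreducibility condition on the $4$-torsion, which holds outside a thin set. With no hypothesis at all, we obtain twists whose rank is positive and bounded in terms of the genus alone. This extends theorems of Koymans--Morgan and Koymans--Pagano.
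\end{abstract}

\section{Introduction}
\subsection{Background and results}
Let $K$ be a number field, let $a_1,\dots,a_{2g+1}\in O_K$ be distinct, and put
\begin{equation}\label{eC}
C:\ y^2=(x-a_1)\cdots(x-a_{2g+1}),\qquad J=\mathrm{Jac}(C).
\end{equation}
An odd prime is \emph{multiplicative of type} $\{i,j\}$ if $a_i-a_j$ has valuation $1$ there and the differences for all other pairs are units. Koymans and Morgan \cite[Theorem 1.3]{KM} showed that $J$ has infinitely many quadratic twists of rank $1$ if it is \emph{generic}. This means that there are $4g^2+4g-1$ multiplicative primes of prescribed types, all but $2g$ of them of large norm.

Our first theorem removes this assumption completely in genus $1$. We say that $d$ \emph{agrees with $d_0$ on} a set of places $\Sigma$ if $d/d_0$ is a square in $K_v$ for all $v\in\Sigma$.

\begin{theorem}\label{tE}
Let $E/K$ be an elliptic curve with $E[2]\subseteq E(K)$. Suppose that $E^{d_0}$ has root number $-1$, and let $\Sigma$ be a finite set of places. Then there are infinitely many $d\in K^\times/K^{\times2}$, agreeing with $d_0$ on $\Sigma$, such that $\rk E^d(K)=1$ and $\Sha(E^d)[2^\infty]$ is finite.
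\end{theorem}

The hypothesis is necessary. Indeed, the $2$-parity theorem \cite{DD2} shows that a twist as in the conclusion has root number $-1$. By \cite{DD1}, the root number is constant under twisting only if $K$ has no real place and $E$ acquires everywhere good reduction over an abelian extension of $K$. This gives the following.

\begin{corollary}
Let $E/K$ be an elliptic curve with $E[2]\subseteq E(K)$. If $K$ has a real place, or if $j(E)\notin O_K$, then infinitely many quadratic twists of $E$ have rank $1$.
\end{corollary}

To treat arbitrary genus, define $\rho(\sigma)\in\End(J[2])$ for $\sigma\in G_K$ by
$$\rho(\sigma)(2y)=\sigma y-y\qquad(y\in J[4]).$$

\begin{mydef}
A subspace of $J[2]$ is \emph{stable} if every $\rho(\sigma)$ maps it into itself. We call $J$ \emph{$4$-irreducible} if $0$ and $J[2]$ are the only stable subspaces, and $0$ and $1$ are the only endomorphisms of $J[2]$ commuting with every $\rho(\sigma)$.
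\end{mydef}

\begin{theorem}\label{tJ}
Suppose that $J$ is $4$-irreducible and that $\dim\Sel(J^{d_0})$ is odd. Let $\Sigma$ be a finite set of places. Then there are infinitely many $d\in K^\times/K^{\times2}$, agreeing with $d_0$ on $\Sigma$, such that $\rk J^d(K)=1$ and $\Sha(J^d)[2]=0$.
\end{theorem}

Again the parity condition is necessary for the conclusion. Both hypotheses are easy to test.

\begin{corollary}\label{cGraph}
The Jacobian $J$ has infinitely many quadratic twists of rank $1$ in each of the following cases.
\begin{itemize}
\item[(i)] The types of the multiplicative primes are the edges of a connected graph on $\{1,\dots,2g+1\}$.
\item[(ii)] The $a_i-a_j$ with $i<j$ are independent in $K^\times/\pm K^{\times2}$, and either there is one multiplicative prime, or $g$ is odd and $K$ has a real place.
\end{itemize}
\end{corollary}

Part (i) contains the rank statement of \cite[Theorem 1.3]{KM}. It needs only $2g$ primes, with no condition on their norms. The independence in (ii) holds outside a thin set of tuples $(a_i)$, and we will see that it implies $4$-irreducibility.

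Some assumption is unavoidable for rank $1$. For an odd prime $\ell$, every twist of the Jacobian of $y^2=x^\ell-1$ over $\mathbb{Q}(\zeta_\ell)$ has rank divisible by $\ell-1$. Our last result holds for every curve.

\begin{theorem}\label{tB}
For every number field $K$ and every curve \eqref{eC}, there are infinitely many $d\in K^\times/K^{\times2}$ with $1\le\rk J^d(K)\le 6g^2+3g+2$.
\end{theorem}

One expects twists of rank $1$ whenever $\End_K(J)=\mathbb{Z}$ and some twist has odd $2$-Selmer rank. Theorem \ref{tE} proves this for $g=1$. For $g\ge2$ we do not prove it in the thin set of cases where $J$ is not $4$-irreducible. Nor do we treat curves with irrational Weierstrass points.

\subsection{Related results}
Over $\mathbb{Q}$, Theorem \ref{tE} is known through the work of Gross--Zagier and Kolyvagin. Over a general number field, Koymans--Pagano \cite{KP} found twists of rank $1$ for curves with nine suitable primes of split multiplicative reduction. They posed the problem of covering all curves with full $2$-torsion whose $2^\infty$-Selmer distribution is known. Theorem \ref{tE} answers this, and needs no knowledge of that distribution.

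Zywina \cite{Z1,Z2} constructs elliptic curves of each rank $r\le4$ over every number field, by specialising well-chosen families. Achenjang--Woo \cite{AW} find infinitely many twists of rank $2$ of a particular curve over $\mathbb{Q}$. Conditions of the same kind as $4$-irreducibility appear in work on the distribution of Selmer groups \cite{SD,Smi,BM}. For twists of odd Selmer rank, that work does not produce rational points.

\subsection{Overview of the paper and method of proof}
As in \cite{KP,KM}, we twist by a value of the binary form $z\prod_i(x-a_iz)$, so that there is an obvious point, and we control the factorisation with Kai's theorem \cite{Kai}. Combining prime values with descent in this way goes back at least to \cite{CSS}. In \cite{KP,KM} the multiplicative primes serve to prepare a large Selmer group, which Kai's primes then cut down. We proceed differently.

Section \ref{sPre} contains preliminaries. In \S\ref{ssPrimes} we show that a Selmer class which looks locally like a point of $C^d$ can be exchanged for a rational point on another twist, \emph{without changing the Selmer rank}. Congruences determine all but one of the relevant Legendre symbols. We control the last one by a linear substitution, suggested by the multiplicativity of Mennicke symbols.

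It then remains to make the Selmer group small while retaining such a class. In \S\ref{ssAny} we do this by a first moment computation with random Legendre symbols, in the tradition of \cite{HB,SD} but conditioned on the marked class. For elliptic curves, in \S\ref{ssEll}, we first move to the best curve in the isogeny class and then add primes in the manner of \cite{MR,KMR}. The same choice of isogeny gives Theorem \ref{tB} in \S\ref{ssBounded}.

\section{Preliminaries}\label{sPre}
\subsection{Descent and quadratic twists}
Let $A/K$ be an abelian variety of dimension $g$ with $M:=A[2]\subseteq A(K)$, and put $h=2g$. We regard groups of square classes as $\F$-vector spaces, so that $H^1(K,M)=K^\times/K^{\times2}\otimes M$, and similarly locally. For a prime $p$, the \emph{residue} $\partial_p$ is given by $\partial_p(a\otimes x)=v_p(a)x$.

Identify $A^d[2]$ with $M$, write $\delta_d$ for the connecting maps of $A^d$, and put $\delta=\delta_1$. Define $\rho$ and stable subspaces as for $J$. For $x\in M$ we have
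\begin{equation}\label{eTw}
\delta(x)(\sigma)=\rho(\sigma)x,\qquad \delta_d(x)=\delta(x)+d\otimes x.
\end{equation}
Let $p$ be an odd prime of good reduction for $A$. If $v_p(d)$ is even, the Selmer condition for $A^d$ at $p$ is $\partial_p\alpha=0$. If $v_p(d)$ is odd, it is
\begin{equation}\label{eRam}
\alpha=\delta_d(\partial_p\alpha)\quad\text{in }H^1(K_p,M).
\end{equation}
For these facts see \cite[Lemmas 2.8, 2.11, 2.12]{KM}, whose proofs do not use the polarisation.

Now take $A=J$, and let $e:M\times M\to\F$ be the Weil pairing. Put $n=2g+2$ and
$$L_i=x-a_iz,\quad D_i=[(a_i,0)]-[\infty]\quad(i<n),\qquad L_n=z,\quad D_n=0.$$
Then $e(D_i,D_j)=1$ for distinct $i,j<n$. Moreover,
\begin{equation}\label{eKer}
\F^n\to M\oplus\F,\quad \mathbf{e}_i\mapsto(D_i,1),\quad\text{is onto, with kernel spanned by }(1,\dots,1).
\end{equation}
Embed $C^d$ in $J^d$ using $\infty$. Suppose that $(x,z)$ lies over $K$ or a completion, and that $\prod_iL_i(x,z)$ is $d$ times a non-zero square. Then $x/z$ is the abscissa of a point $P$ on the twist $C^d:dy^2=\prod_i(x-a_i)$. The usual descent formula \cite[Lemma 2.1]{KM} reads
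\begin{equation}\label{eKum}
\delta_d(P)=\sum_{i=1}^n L_i(x,z)\otimes D_i.
\end{equation}

We call a finite set of places $S$ \emph{large} if the ring $O_S$ of $S$-integers is a principal ideal domain and $S$ contains the archimedean places, the primes of bad reduction, the primes dividing $2\prod_{i<j}(a_i-a_j)$, and the primes of norm at most $4g+2$. Put
$$Q_S=\bigoplus_{v\in S}K_v^\times/K_v^{\times2},\qquad U_S=O_S^\times/O_S^{\times2},\qquad K_S=K(\sqrt{U_S}).$$
Let $\la\,,\ra$ be the sum of the $\F$-valued Hilbert symbols on $Q_S$. We use the following standard facts.
\begin{itemize}
\item We have $\dim Q_S=2|S|$, and $U_S$ embeds in $Q_S$ with $U_S^\perp=U_S$.
\item The field $K_S$ is the maximal multiquadratic extension unramified outside $S$, and $Q_S/U_S=\Gal(K_S/K)$. The class of a prime element of $O_S$ maps to its Frobenius.
\end{itemize}
As $\delta(M)\subseteq U_S\otimes M$, we may view $\rho$ as the linear map on $Q_S$ given by $\rho(\omega)x=\la\omega,\delta(x)\ra$. Put $\epsilon(\omega)=\la\omega,\omega\ra=\la\omega,-1\ra$, which is also linear. For $A=J$, Galois equivariance of the Weil pairing on $J[4]$ shows that the adjoint of $\rho(\omega)$ under $e$ is
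\begin{equation}\label{eAdj}
\rho(\omega)^*=\rho(\omega)+\epsilon(\omega).
\end{equation}
Finally, put $\W^d_v=\delta_d(A^d(K_v))$ and $\W^d=\bigoplus_{v\in S}\W_v^d\subseteq Q_S\otimes M$. We omit $d$ when it is $1$.

\subsection{Variation of Selmer groups}
Let $S$ be large, and let $(\pi_p)_{p\in P}$ be finitely many pairwise non-associate prime elements of $O_S$. Let $\omega_p\in Q_S$ be the class of $\pi_p$. For $p\neq q$, define $\ell_{pq}\in\F$ by $(\pi_q/\pi_p)=(-1)^{\ell_{pq}}$. Hilbert reciprocity gives
\begin{equation}\label{eRec}
\ell_{pq}+\ell_{qp}=\la\omega_p,\omega_q\ra.
\end{equation}
Conversely, any $(\omega_p)$ and $(\ell_{pq})$ satisfying \eqref{eRec} arise in this way. To see this, choose the $\pi_p$ one at a time, using weak approximation and the existence of primes in ray classes.

\begin{lemma}\label{lEq}
For $d=\prod_p\pi_p$, the group $\Sel(A^d)$ consists of the classes $u+\sum_p\pi_p\otimes x_p$, with $u\in U_S\otimes M$ and $x_p\in M$, such that
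\begin{gather}
u+\sum_p\omega_p\otimes x_p\in\W^d,\label{eS}\\
\sum_{q\ne p}\ell_{pq}(x_p+x_q)=\la\omega_p,u\ra+\rho(\omega_p)x_p\qquad\text{for all }p\in P.\label{eP}
\end{gather}
In particular, its dimension depends only on $(\omega_p)$ and $(\ell_{pq})$.
\end{lemma}

\begin{proof}
The classes of this shape are those unramified outside $S$ and the $\pi_p$, and \eqref{eS} is the condition at $S$. By \eqref{eTw} and \eqref{eRam}, the condition at $\pi_p$ is the local vanishing of the unramified class $u+\delta(x_p)+\sum_{q\neq p}\pi_q\otimes(x_p+x_q)$. Evaluating on Frobenius gives \eqref{eP}.
\end{proof}

\begin{lemma}\label{lProb}
Fix $(\omega_p)$, and choose $(\ell_{pq})$ uniformly subject to \eqref{eRec}. Let $y_p,r_p$ be vectors in an $\F$-vector space. Let $Y$ be the span of the $y_p+y_q$, and put $k=\dim Y$. The probability that $\sum_{q\ne p}\ell_{pq}(y_p+y_q)=r_p$ for all $p$ is $2^{-k(|P|-1)+k(k-1)/2}$ if
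\begin{itemize}
\item[(a)] $r_p\in Y$ for all $p$,
\item[(b)] $\sum_pr_p=\sum_{p\ne q}\la\omega_p,\omega_q\ra y_p$,
\item[(c)] $\sum_p(r_p\otimes y_p+y_p\otimes r_p)=\sum_{p\ne q}\la\omega_p,\omega_q\ra y_p\otimes y_q$,
\end{itemize}
and it is $0$ otherwise. The sums over $p\neq q$ run over ordered pairs.
\end{lemma}

\begin{proof}
Necessity follows by substituting and using \eqref{eRec}. For the rest, subtract one fixed solution of \eqref{eRec}. We may then assume that $\ell$ is symmetric and that the right sides of (b) and (c) vanish.

The equations now say $Zy=r$, where $Z$ is a uniformly random symmetric matrix with zero row sums. Translate $y$ so that $y_{p_0}=0$ for some $p_0$, and delete the row and column $p_0$. By (b), the deleted equation is redundant. Then $Z$ is an arbitrary symmetric matrix of size $|P|-1$. In a basis of $Y$, the matrix $y$ has $k$ independent columns, and (c) says that $y^{T}r$ is symmetric. After a change of basis, $Zy$ consists of the first $k$ columns of $Z$. These are uniformly distributed subject to the top $k\times k$ block being symmetric.
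\end{proof}

We also need the parity formula of \cite[Theorem 10.12]{Mor}; see also \cite{Yu}. It states that
\begin{equation}\label{ePar}
\dim\Sel(J^d)-\dim\Sel(J)\equiv\sum_{v}\dim\W_v/(\W_v\cap\W_v^d)\bmod2.
\end{equation}
A place outside $S$ contributes $0$ or $2g$. So the parity of $\dim\Sel(J^d)$ depends only on the class of $d$ in $Q_S$.

\subsection{Isogenies}
The next lemma rests on the local invariants used by Cassels and Tate to prove that the Birch and Swinnerton-Dyer formula is isogeny invariant; see \cite[I.7]{Mil}.

\begin{lemma}\label{lIso}
There is an abelian variety $A$, isogenous to $J$ over $K$ and with $A[2]\subseteq A(K)$, such that
$$\dim\big(\W\cap(Q_S\otimes Y)\big)\le|S|\dim Y$$
for every large $S$ and every stable subspace $Y\subseteq A[2]$.
\end{lemma}

\begin{proof}
For an isogeny $\phi$, put $\tau(\phi)=\prod_v|\mathrm{coker}\,\phi_v|/|\ker\phi_v|$, where $\phi_v$ is the map on $K_v$-points. The factor at a prime of good reduction not dividing $\deg\phi$ is $1$, and $\tau$ is multiplicative under composition. If $\phi$ is an endomorphism, comparing Haar measures shows that the factor at $v$ is $|\det\mathrm{Lie}(\phi)|_v^{-1}$. So $\tau(\phi)=1$ by the product formula. Hence $\tau(J\to A)$ depends only on the isomorphism class of $A$.

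The isogeny class of $J$ is finite \cite{Fal}. Among its members with full rational $2$-torsion, choose $A$ to maximise $\tau(J\to A)$. If $Y$ is stable, then $(A/Y)[2]=\{y\in A:2y\in Y\}/Y$ is rational, so $\tau(A\to A/Y)\le1$. For this isogeny, the cokernel at $v$ is $\W_v\cap H^1(K_v,Y)$. Therefore $\tau(A\to A/Y)=|\W\cap(Q_S\otimes Y)|/|Y|^{|S|}$.
\end{proof}

\section{Twisting and additive combinatorics}
We begin with two reductions. First, we may assume that $d_0=1$. Indeed, twisting preserves the shape \eqref{eC}, and by \eqref{eTw} it changes each $\rho(\sigma)$ only by a scalar.

Second, it suffices to find, for each large $S$, one non-square $d$ which is a square at all places of $S$ and has the required properties. Infinitely many then follow by adding to $S$ places at which the values already found are non-squares.

\subsection{Finding prime elements}\label{ssPrimes}
We use the following consequence of the asymptotic formula in \cite[Theorem 12.1]{Kai}, which is also the input of \cite{KM}.

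\begin{theorem}[Kai]\label{tKai}
Let $\psi_1,\dots,\psi_r\in O_K[X,Y]$ have degree $1$ and pairwise non-proportional linear parts. Suppose that no prime divides all values of $\prod_i\psi_i$ on $O_K^2$. Let $\Omega$ be a translate of a non-empty open convex cone in $(K\otimes\mathbb{R})^2$. Then there is a point of $O_K^2\cap\Omega$ at which the $\psi_i$ generate pairwise distinct prime ideals.
\end{theorem}

\begin{lemma}\label{lPrimes}
Let $T$ be large. For $v\in T$, let $(x_v,z_v)\in K_v^2$ be a point at which no $L_i$ vanishes. Suppose that the class of each ideal
$$\mathfrak{a}_i=\prod_{v\in T\text{ finite}}\mathfrak{p}_v^{\,v(L_i(x_v,z_v))}$$
is a square in the class group of $K$. Then there are $(x,z)\in K^2$ and pairwise non-associate prime elements $b_1',\dots,b_n'$ of $O_T$ such that
$$L_i(x,z)\in b_i'K^{\times2},\qquad b_i'\in L_i(x_v,z_v)K_v^{\times2}\quad(v\in T).$$
Moreover, the sign $(b_1'/b_n')$ can be prescribed.
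\end{lemma}

\begin{proof}
Scaling by squares, we may assume that the local points at finite places are integral. Choose distinct primes $\mathfrak{r}_i\notin T$ such that $\mathfrak{a}_i\mathfrak{r}_i^2$ is principal, say equal to $(c_i)$. At $\mathfrak{r}_i$, choose an integral local point where $L_i$ has valuation $2$ and the other forms are units.

Let $\mu$ generate a sufficiently high power of the product of the $\mathfrak{r}_i$ and the finite primes of $T$. Pick $(x_0,z_0)\in O_K^2$ congruent modulo $\mu$ to all these local points, and such that $L_i(x_0,z_0)$ has the sign of $L_i(x_v,z_v)$ at each real $v$. Pick a totally positive prime element $\varpi\equiv1\bmod\mu z_0$ of $O_K$ not dividing $\prod_iL_i(x_0,z_0)$. Put
$$x^\sharp=x+\frac{\varpi-1}{z_0}(z_0x-x_0z),\qquad L_i^\sharp(x,z)=L_i(x^\sharp,z)\quad(i<n).$$
The substitution $(x,z)\mapsto(x^\sharp,z)$ is integral, fixes $(x_0,z_0)$, and is the identity modulo $\mu$. Furthermore
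$$x^\sharp\equiv\varpi x\bmod z,\qquad L_i^\sharp\equiv L_i(x_0,z_0)z/z_0\bmod\varpi.$$
The second congruence shows that no $L_i^\sharp$ is proportional to an $L_j$ with $j<n$. Hence the $2n-1$ forms $L_i,L_i^\sharp$ are pairwise non-proportional.

Choose $\lambda\in O_K$ such that $\lambda z_0/c_n$ is a non-square unit modulo $\varpi$. Restrict $(x,z)$ to the coset of $\mu\varpi O_K^2$ defined by
$$(x,z)\equiv(x_0,z_0)\bmod\mu,\qquad(x,z)\equiv\lambda(x_0,z_0)\bmod\varpi.$$
In coordinates on this coset, $L_i/c_i$ and $L_i^\sharp/c_i$ are integral polynomials of degree $1$, and their values are coprime to $\mu\varpi$. Any other prime has norm at least $4g+3=2n-1$, and modulo it each of the forms vanishes at just one point of the projective line. So there is no fixed prime divisor.

Apply Theorem \ref{tKai} on the cone where $L_i$ and $L_i^\sharp$ have the signs of $L_i(x_0,z_0)$ at all real places. We obtain $(x,z)$ such that the $L_i(x,z)/c_i$ and $L^\sharp_i(x,z)/c_i$ generate distinct primes not dividing $\mu\varpi$. Dividing $L_i(x,z)$ by the square of a generator of $\mathfrak{r}_iO_T$ gives elements $b_i'$ as required. The pair $(x^\sharp,z)$ gives a second solution in the same way.

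Finally put $\pi=z/c_n$. Quadratic reciprocity and the choice of $\lambda$ give $(\varpi/\pi)=(\pi/\varpi)=-1$. For the two solutions, $(b_1'/b_n')$ equals $(x/\pi)$ and $(\varpi x/\pi)$ respectively. So both signs occur.
\end{proof}

In the situation of Lemma \ref{lPrimes}, put $d'=\prod_ib_i'$. Then
\begin{equation}\label{ePos}
\rk J^{d'}(K)\ge1.
\end{equation}
Indeed, by \eqref{eKum} there is a rational point with class $\sum_ib_i'\otimes D_i$. This class has residue $D_i$ at $b'_i$, whereas $\delta_{d'}(x)$ has residue $x$ at every $b_i'$. Hence $\dim J^{d'}(K)/2J^{d'}(K)\ge2g+1$.

\begin{mydef}
Let $S$ be large, let $d\in K^\times$ and let $\alpha\in\Sel(J^d)$. Write $R(d)$ for the set of primes outside $S$ where $d$ has odd valuation. We call $(d,\alpha)$ an \emph{auxiliary pair} if:
\begin{itemize}
\item[(A1)] for each $v\in S$, the restriction of $\alpha$ lies in $\delta_d(C^d(K_v))$;
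\item[(A2)] for each $p\in R(d)$, we have $\partial_p\alpha\in\{D_1,\dots,D_n\}$;
\item[(A3)] for each $i$, some $q_i\in R(d)$ splits completely in $K_S$ and has $\partial_{q_i}\alpha=D_i$.
\end{itemize}
\end{mydef}

\begin{theorem}\label{tTransfer}
Let $(d,\alpha)$ be an auxiliary pair. Then there is a non-square $d'$, agreeing with $d$ on $S$, such that $\dim\Sel(J^{d'})=\dim\Sel(J^d)$ and $\rk J^{d'}(K)\ge1$. In particular, if $\dim\Sel(J^d)=2g+1$, then $\rk J^{d'}(K)=1$ and $\Sha(J^{d'})[2]=0$.
\end{theorem}

\begin{proof}
Put $T=(S\cup R(d))\setminus\{q_1,\dots,q_n\}$. By \eqref{eKer}, there are $b_1,\dots,b_n\in U_{S\cup R(d)}$ with
$$\alpha=\sum_ib_i\otimes D_i,\qquad d=\prod_ib_i,$$
and they are unique up to a common factor. By (A3) and \eqref{eKer}, we can choose this factor so that, among the $b_j$, only $b_i$ has odd valuation at $q_i$. We may then represent $b_i$ by a generator of $q_iO_T$.

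For every $v\in T$, the restriction of $\alpha$ comes from a point of $C^d(K_v)$. For $v\in S$ this is (A1). Otherwise it comes from a Weierstrass point, by (A2) and \eqref{eRam}. As $\delta_d$ is locally constant, we may move the point so that it is not a Weierstrass point. Let $t_v$ be its abscissa. By \eqref{eKum} and \eqref{eKer}, the tuples $(L_i(t_v,1))_i$ and $(b_i)_i$ of local square classes differ by a common factor. Rescaling $(t_v,1)$, we obtain $(x_v,z_v)$ with $L_i(x_v,z_v)\in b_iK_v^{\times2}$ for all $i$.

Up to squares, the ideal $\mathfrak{a}_i$ of Lemma \ref{lPrimes} is $b_iq_i^{-1}$. Its class is a square because $q_i$ splits in $K_S$, which contains every unramified quadratic extension of $K$. The lemma therefore provides $b_1',\dots,b_n'$ with the same classes $\omega_i\in Q_T$ as the $b_i$, and with $(b_1'/b_n')=(b_1/b_n)$. Put $d'=\prod_ib_i'$.

We use Lemma \ref{lEq} with $T$ in place of $S$. Let $\ell_{ij}$ and $\ell_{ij}'$ be the symbols of the two systems of primes, and put $\Delta_{ij}=\ell_{ij}+\ell_{ij}'$. By \eqref{eRec}, $\Delta$ is symmetric. Both $\sum_ib_i\otimes D_i$ and $\sum_ib_i'\otimes D_i$ are Selmer classes, the latter by \eqref{eKum}. Subtracting their equations \eqref{eP} gives
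$$\sum_{j\ne i}\Delta_{ij}(D_i+D_j)=0\qquad\text{for all }i.$$
By \eqref{eKer}, $\Delta_{ij}$ is independent of $j\ne i$. By symmetry $\Delta$ is constant, and $\Delta_{n1}=0$ by construction. So $\ell=\ell'$, and the two Selmer groups have the same dimension. Together with \eqref{ePos}, this proves the theorem.
\end{proof}

\subsection{Finding auxiliary twists in any genus}\label{ssAny}
Theorem \ref{tJ} follows from Theorem \ref{tTransfer}, the parity formula \eqref{ePar}, and the next result.

\begin{proposition}
Let $J$ be $4$-irreducible and let $S$ be large. There is an auxiliary pair $(d,\alpha)$ such that $d$ is a square at all places of $S$ and $\dim\Sel(J^d)\le2g+2$.
\end{proposition}

\begin{proof}
Put $s=|S|$. Let $P=P_1\sqcup\dots\sqcup P_n$ with $|P_i|=N$, and put $D_p=D_i$ for $p\in P_i$. We let $N\to\infty$, with implied constants depending on $J$ and $S$.

\paragraph{The probability space.} Choose $(\omega_p)\in Q_S^P$ uniformly subject to $\sum_{p\in P_i}\omega_p=0$ for each $i$. After omitting one index from each $P_i$, the $\omega_p$ are independent and uniform. Write $\rho_p=\rho(\omega_p)$ and $\epsilon_p=\epsilon(\omega_p)$. These also sum to zero over each $P_i$. Hence conditions (a)--(c) of Lemma \ref{lProb} hold for $y_p=D_p$ and $r_p=\rho_pD_p$, both sides of (b) and (c) being zero.

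We may therefore choose $(\ell_{pq})$ uniformly among the solutions of \eqref{eRec} for which $u=0$, $x_p=D_p$ satisfies \eqref{eP}. Realise these data by primes $\pi_p$, and put
$$d=\prod_p\pi_p,\qquad\alpha=\sum_p\pi_p\otimes D_p.$$
Both are trivial at all places of $S$, and $\alpha\in\Sel(J^d)$. So (A1) holds, using the point $\infty$, and (A2) is clear. With probability $1-o(1)$, each $P_i$ contains an index with $\omega_p=0$, which gives (A3). By Markov's inequality, it now suffices to prove that
\begin{equation}\label{eMoment}
\mathbb{E}\,|\Sel(J^d)|\le6\cdot2^h+o(1),
\end{equation}
since then $|\Sel(J^d)|<2^{h+3}$ with probability at least $1/4-o(1)$.

We sum, over all $(u,x)$, the probability that \eqref{eS} and \eqref{eP} hold. Let $\rho$ act diagonally on $M^2$, and put
$$y_p=(D_p,x_p),\qquad r_p=\rho_py_p+(0,\la\omega_p,u\ra).$$
The span $Y\subseteq M^2$ of the $y_p+y_q$ projects onto the first factor. So $\dim Y=h+j$ with $0\le j\le h$. Apply Lemma \ref{lProb} to $(y_p)$ and to $(D_p)$, and divide. Given $(\omega_p)$, we find that \eqref{eP} holds with probability
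\begin{equation}\label{eCond}
2^{-j(|P|-1)+hj+j(j-1)/2}
\end{equation}
if (a)--(c) hold for these $y_p$ and $r_p$, and with probability $0$ otherwise.

\paragraph{The terms with $j<h$.} Fix $u$, $Y$, and the coset $\mathcal{Y}$ of $Y$ containing the $y_p$. There are $O(1)$ such choices, and each leaves $2^j$ possibilities for every $x_p$. Call $y\in\mathcal{Y}$ \emph{bad} if the linear map
$$Q_S\to M^2/Y,\qquad\omega\mapsto\rho(\omega)y+(0,\la\omega,u\ra)$$
is non-zero. Condition (a) has probability at most $2^{n-b}$, where $b$ is the number of $p$ with $y_p$ bad.

Suppose that $\mathcal{Y}$ has a bad element. The elements that are not bad form a proper affine subspace, possibly empty. The elements with first coordinate among the $D_i$ affinely span $\mathcal{Y}$, so one of them is bad. Consequently
$$\sum_x2^{n-b}\le2^{n}\,2^{j|P|}(1-2^{-j-1})^N.$$
By \eqref{eCond}, these terms contribute $o(1)$.

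Suppose that there is no bad element. Then every $\rho(\omega)$ preserves $Y$. So $Y\cap(0\oplus M)$ is a stable subspace of dimension $j<h$, and hence is zero. Thus $Y$ is the graph of an endomorphism commuting with $\rho$, which must be a scalar $c\in\F$. It follows that $x_p=cD_p+x_0$ for some $x_0\in M$. Since $(0,x_0)$ is not bad, $u=\delta(x_0)$. There are only $2\cdot2^h$ such pairs $(u,x)$.

\paragraph{The terms with $j=h$.} The number of $x$ which omit some value of $M$ on some $P_i$ is $o(2^{h|P|})$. By \eqref{eCond}, they contribute $o(1)$. So fix $x$ taking every value on every $P_i$.

Fix also $u$, and the value $\xi\in\W$ of the left side of \eqref{eS}. Since $|J(K_v)/2J(K_v)|=|2|_v^{-g}\,2^h$, the product formula gives $\dim\W=sh$. So there are $2^{2sh}$ pairs $(u,\xi)$.

In (b) and (c), write the sum over $p\ne q$ as the sum over all pairs plus the diagonal. Use \eqref{eAdj} and $\sum_{p\in P_i}\omega_p=0$. Then \eqref{eS}, the second component of (b), and the last two blocks of (c) give
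\begin{gather*}
\sum_p\omega_p\otimes x_p=\xi+u,\qquad\sum_p\rho_p^*x_p=0,\\
\sum_p(\rho_pD_p\otimes x_p+D_p\otimes\rho_p^*x_p)=0,\qquad\sum_p(\rho_px_p\otimes x_p+x_p\otimes\rho_p^*x_p)=\theta.
\end{gather*}
Here $\theta$ depends only on $u$ and $\sum_p\omega_p\otimes x_p$, and hence only on $(u,\xi)$. The left sides define a linear map from our space of tuples $(\omega_p)$ to a space of dimension $2sh+h+2h^2$. The equations therefore hold with probability at most $2^{a-2sh-h-2h^2}$, where $a$ is the dimension of the annihilator of the image.

A functional on the target is given by a functional $\Lambda$ on $Q_S\otimes M$, a vector $w\in M$, and $\varphi,\psi\in\End(M)$. Its value on the image of $(\omega_p)$ is $\sum_pF(\omega_p,D_p,x_p)$, where
$$F(\omega,D,x)=\Lambda(\omega\otimes x)+e(w,\rho(\omega)^*x)+e([\varphi,\rho(\omega)]D,x)+e([\psi,\rho(\omega)]x,x).$$
If it annihilates the image, then $F(\,\cdot\,,D_p,x_p)$ is constant as $p$ runs over each $P_i$. Since $x_p$ takes all values there, including $0$, we get $F(\omega,D_i,x)=0$ for all $\omega$, $i$ and $x$.

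Comparing with $D_n=0$ shows that $\varphi$ commutes with $\rho$, so $\varphi\in\F$. Next, $e([\psi,\rho(\omega)]x,x)$ must be linear in $x$. By \eqref{eAdj}, its polarisation is $e([\psi+\psi^*,\rho(\omega)]x,x')$. So $\psi+\psi^*\in\F$, which leaves at most $2^{1+h(h+1)/2}$ choices of $\psi$. Finally, $\Lambda$ is determined by $w$ and $\psi$. Hence $a\le h+2+h(h+1)/2$.

Multiplying the number of triples $(x,u,\xi)$ by \eqref{eCond} and by the probability just found, the total contribution is at most
$$2^{h|P|+2sh}\cdot2^{-h(|P|-1)+h^2+h(h-1)/2}\cdot2^{h+2+h(h+1)/2-2sh-h-2h^2}=4\cdot2^h.$$
This proves \eqref{eMoment}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cGraph}]
Put $D_{ij}=D_i+D_j$. Suppose that $\sigma$ moves $\sqrt{\pm(a_i-a_j)}$ and fixes the square roots of all other differences. The formula for $\delta(D_k)$ in \cite[Lemma 2.1]{KM} then gives $\rho(\sigma)x=e(x,D_{ij})D_{ij}$. In both cases, such $\sigma$ exist for all edges $\{i,j\}$ of a connected graph on $\{1,\dots,2g+1\}$. In (i) we take inertia elements, and in (ii) we use Kummer theory.

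The corresponding $D_{ij}$ span $M$, so a non-zero stable subspace contains one of them. Adjacent edges have Weil pairing $1$, so it contains all of them. If $\varphi$ commutes with $\rho$, it preserves the line spanned by such a $D_{ij}$. Then $\varphi$ or $\varphi+1$ has a non-zero stable kernel, and $\varphi\in\F$. Hence $J$ is $4$-irreducible.

It remains to show that both parities occur. Take $d$ to be a non-square at one place $v\in S$ and a square at the others. If $v$ is multiplicative and $d$ is a unit there, the term at $v$ in \eqref{ePar} is $1$, by \cite[Lemma 2.16]{KM}. If $v$ is real, with complex conjugation $c$, then $\W_v$ and $\W_v^d$ have dimension $g$ and are generated by the $2$-torsion. By \eqref{eTw} they correspond to the images of $\rho(c)$ and $\rho(c)+1$, which together span $M$. So they meet trivially, and the term at $v$ is $g$. Now apply Theorem \ref{tJ}.
\end{proof}

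\subsection{Finding auxiliary twists of elliptic curves}\label{ssEll}
We now prove Theorem \ref{tE}. Its hypothesis and conclusion are invariant under isogeny, so we may assume that $E=C=J$ is the curve provided by Lemma \ref{lIso}. By the $2$-parity theorem (\cite{DD2}; see \cite[Lemma 2.3]{KP}), $\dim\Sel(E)$ is odd. Fix a large set $S$.

Call $d$ \emph{rich} if it is a square at all places of $S$, and every element of $\Gal(K_S/K)$ is the Frobenius of at least $|S|+3$ primes in $R(d)$. Rich elements exist: choose the $\omega_p$ in equal pairs. For rich $d$, put
$$T=S\cup R(d),\qquad H_d=\Gal(\overline K/K_S(\sqrt d)),\qquad V_d=\Sel(E^d)/\delta_d(M).$$
By \eqref{ePar}, $\dim V_d$ is odd. We view classes as homomorphisms on $G_K$. Those in $\delta_d(M)$ vanish on $H_d$, so $V_d$ can be evaluated on $H_d$. Let $I_d\subseteq M$ be the span of all the values so obtained.

For non-zero $m\in M$, put $\eta_m=e(\delta(m),m)\in U_S$. Define
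$$\mathcal{X}=\bigoplus_{v\in T}\{a\in K_v^\times/K_v^{\times2}:a\otimes m\in\W_v^d\},\qquad X_d=U_T\cap\mathcal{X},\qquad X_d^*=U_T\cap\mathcal{X}^\perp.$$
Thus $X_d$ consists of the $a$ with $a\otimes m\in\Sel(E^d)$.

\begin{lemma}\label{lRich}
Let $d$ be rich and let $m\in M$ be non-zero.
\begin{itemize}
\item[(i)] The map $V_d\to\mathrm{Hom}(H_d,M)$ is injective. In particular, $I_d\neq0$.
\item[(ii)] If $I_d=\F m$, then $\Sel(E^d)=\delta_d(M)+X_d\otimes m$.
\item[(iii)] If $I_d=\F m$, then some $b\in X_d^*$ is non-trivial on $H_d$.
\end{itemize}
\end{lemma}

\begin{proof}
By richness, an element of $U_S$ which is trivial at all $p\in R(d)$ is trivial. Similarly, an element of $U_S$ which is trivial at all those $p\in R(d)$ where $\eta_m$ is trivial lies in $\F\eta_m$.

(i) Let $\alpha\in\Sel(E^d)$ vanish on $H_d$. After adding an element of $\delta_d(M)$, we have $\alpha\in U_S\otimes M$. By \eqref{eRam} it is trivial at all $p\in R(d)$, so it is zero.

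(ii) Let $\alpha\in\Sel(E^d)$. The character $\kappa=e(\alpha,m)$ vanishes on $H_d$. After adding an element of $\delta_d(M)$ to $\alpha$, we have $\kappa\in U_S$. Then $\partial_p\alpha\in\F m$ for each $p\in R(d)$. By \eqref{eRam}, $\kappa$ is locally either trivial or equal to $\eta_m$. Hence $\kappa\in\F\eta_m$. Adding $\delta_d(m)$ if necessary, we get $\kappa=0$. This means that $\alpha=a\otimes m$ for some $a$.

(iii) Let $p\in R(d)$. By \eqref{eRam}, the component of $\mathcal{X}$ at $p$ is a ramified line if $\eta_m$ is trivial at $p$, and is zero otherwise. It follows that $X_d^*\cap U_S\subseteq\F\eta_m$. So the elements of $X_d^*$ that are trivial on $H_d$ form a space of dimension at most $1+\dim\F\eta_m$. On the other hand, $U_T^\perp=U_T$ gives
\begin{align*}
\dim X_d^*&=\dim X_d+|T|-\dim\mathcal{X}\\
&=\dim X_d+\Big(|S|-\dim\big(\W\cap(Q_S\otimes m)\big)\Big)+\#\{p\in R(d):\eta_m\text{ is non-trivial at }p\}.
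\end{align*}
If $\eta_m\neq0$, the middle term is at least $-|S|$ and the last is at least $|S|+3$. So $\dim X_d^*\ge3$.

If $\eta_m=0$, then $\F m$ is stable, so the middle term is non-negative by Lemma \ref{lIso}. Moreover, $X_d\otimes m$ contains $\delta_d(m)\neq0$, and it surjects onto $V_d\ne0$ by (ii). So $\dim X_d^*\ge2$. In both cases (iii) follows.
\end{proof}

We shall modify $d$ as follows. Let $\sigma_1,\dots,\sigma_k\in\Gal(K_T/K)$ have sum zero. Lift them to elements of $Q_T$ with sum zero, and realise these by prime elements $\pi_1,\dots,\pi_k$ of $O_T$. Put $\pi=\prod_j\pi_j$ and $d'=d\pi$. Then $\pi$ is a square at all places of $T$, so $d'$ is rich. The Selmer conditions for $d$ and $d'$ agree away from the $\pi_j$, and they are isotropic for the local Tate pairings. Writing $\partial_j$ for the residue at $\pi_j$, reciprocity gives
\begin{equation}\label{ePT}
\sum_je(\partial_j\alpha',\beta(\sigma_j))=0\qquad\text{for all }\alpha'\in\Sel(E^{d'}),\ \beta\in\Sel(E^d).
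\end{equation}
We will always take $\sigma_1$ to fix $K_S$ and move $\sqrt d$. Then $\delta_d(x)(\sigma_1)=x$ for all $x\in M$. So we may identify
$$V_d=\{\alpha\in\Sel(E^d):\alpha(\sigma_1)=0\},\qquad V_{d'}=\{\alpha'\in\Sel(E^{d'}):\partial_k\alpha'=0\}.$$

\begin{lemma}\label{lMove}
There is a rich $d$ with $\dim V_d=1$ and $I_d=M$.
\end{lemma}

\begin{proof}
Start with any rich $d$. Apply the modification with $k=3$, with $\sigma_2$ in the image of $H_d$, and with $\sigma_3=\sigma_1+\sigma_2$. Let $I\subseteq M$ be the image of $V_d$ under evaluation at $\sigma_2$.

Let $\alpha'\in V_{d'}$. Taking $\beta\in\delta_d(M)$ in \eqref{ePT} gives $\partial_1\alpha'=0$. Taking general $\beta$ then gives $\partial_2\alpha'\in I^\perp$. By \eqref{eRam}, a Selmer class for $d'$ with zero residue at $\pi_j$ is trivial there. Hence there is an exact sequence
\begin{equation}\label{eSeq}
0\to\{\alpha\in V_d:\alpha(\sigma_2)=0\}\to V_{d'}\xrightarrow{\ \partial_2\ }I^\perp.
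\end{equation}

\emph{Case 1: $I_d=M$ and $\dim V_d\ge3$.} We claim that $\sigma_2$ can be chosen with $I=M$. If not, the evaluation maps $V_d\to M$ form a linear space of maps of rank at most $1$, and two of the non-zero ones have different images. Two maps of rank $1$ with different images, whose sum has rank at most $1$, have the same kernel. So all the non-zero evaluation maps have the same kernel, of codimension $1$. This contradicts Lemma \ref{lRich}(i). With $I=M$, the sequence \eqref{eSeq} gives $\dim V_{d'}=\dim V_d-2$.

\emph{Case 2: $I_d=\F m$.} Take $b$ as in Lemma \ref{lRich}(iii). A group is not the union of two proper subgroups, so we can choose $\sigma_2$ with $I=\F m$ and $b(\sigma_2)\ne0$. By \eqref{eSeq} and parity, $\dim V_{d'}=\dim V_d$, and some $\alpha'\in V_{d'}$ has residues $(0,m,0)$ at $(\pi_1,\pi_2,\pi_3)$.

We claim that $I_{d'}=M$. The product of inertia generators at $\pi_2$ and $\pi_3$ lies in $H_{d'}$, and $\alpha'$ takes the value $m$ on it. So if the claim fails, then $I_{d'}=\F m$. Lemma \ref{lRich}(ii) then gives $\alpha'=\delta_{d'}(x)+a\otimes m$ with $a\in X_{d'}$. Comparing residues,
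$$v_{\pi_1}(a)\equiv v_{\pi_3}(a)\not\equiv v_{\pi_2}(a)\bmod2.$$
At the places of $T$, the class $a$ lies in $\mathcal{X}$ and $b$ lies in $\mathcal{X}^\perp$. So Hilbert reciprocity gives $\sum_jv_{\pi_j}(a)b(\sigma_j)=0$. As $\sum_jb(\sigma_j)=0$, this forces $b(\sigma_2)=0$, a contradiction.

Thus Case 2 leads to $I_{d'}=M$ without changing the dimension, and Case 1 lowers the dimension. The process ends at a $d$ as in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tE}]
Take $d$ as in Lemma \ref{lMove}, and let $\alpha\in\Sel(E^d)$ represent the generator of $V_d$. Then $\alpha(H_d)=M$. Given $x\in M$, we can therefore choose $\sigma_1$ as above with $\alpha(\sigma_1)=x$. Apply the modification with $k=2$ and $\sigma_2=\sigma_1$.

Taking $\beta\in\delta_d(M)$ in \eqref{ePT} shows that every element of $V_{d'}$ has zero residue at $\pi_1$. Hence $V_{d'}=V_d$, and this space is spanned by $\alpha+\delta_d(x)$. So
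$$\alpha':=\alpha+\pi\otimes x=\big(\alpha+\delta_d(x)\big)+\delta_{d'}(x)$$
represents the generator of $V_{d'}$. It has the same residues as $\alpha$ on $R(d)$. It has residue $x$ at $\pi_1$, and $\pi_1$ splits completely in $K_S$. Since $\pi$ is ramified at a prime outside $T$, the map $\alpha$ is still surjective on the subgroup of $H_d$ fixing $\sqrt\pi$. That subgroup lies in $H_{d'}$, and $\alpha'=\alpha$ on it. So $\alpha'(H_{d'})=M$, and we may repeat the step.

Doing this for all four $x\in M$ yields a pair satisfying (A3), whose Selmer group has dimension $3$. Conditions (A1) and (A2) are automatic, because $C=E$ and $\{D_1,\dots,D_4\}=M$. Theorem \ref{tTransfer} completes the proof.
\end{proof}

\subsection{Twists of bounded rank}\label{ssBounded}
\begin{proof}[Proof of Theorem \ref{tB}]
Take $A$ as in Lemma \ref{lIso}, put $M=A[2]$, and let $S$ be large. Let $P=\{0,\dots,N\}$. Choose $\omega_1,\dots,\omega_N\in Q_S$ independently and uniformly, let $\omega_0$ be their sum, and choose $(\ell_{pq})$ uniformly subject to \eqref{eRec}. The resulting $d$ is a square at all places of $S$.

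The solutions of \eqref{eS} and \eqref{eP} with $x_0=0$ form a complement to $\delta_d(M)$ in $\Sel(A^d)$. We bound their expected number. Fix $u$ and the span $Y$ of the $x_p$, and put $k=\dim Y$. There are at most $2^{kN}$ choices of $x$. By Lemma \ref{lProb}, given $(\omega_p)$, equation \eqref{eP} has probability at most $2^{-kN+k(k-1)/2}$. It also requires $\la\omega_p,u\ra+\rho(\omega_p)x_p\in Y$ for all $p$.

Unless $Y$ is stable and $u\in U_S\otimes Y$, this last requirement is a non-trivial linear condition on $\omega_p$ for at least one value of $x_p\in Y$. The contribution is then $O((1-2^{-k-1})^N)$, as in \S\ref{ssAny}.

In the remaining case there are $2^{|S|k}$ choices of $u$, and the left side of \eqref{eS} is uniformly distributed in $Q_S\otimes Y$. By Lemma \ref{lIso}, condition \eqref{eS} has probability at most $2^{-|S|k}$. So $Y$ contributes at most $2^{k(k-1)/2}$. By the $q$-binomial theorem,
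$$\sum_{Y\subseteq M}2^{\dim Y(\dim Y-1)/2}=\prod_{j=0}^{h-1}(1+2^j)<5\cdot2^{h(h-1)/2}.$$
Hence, for large $N$, some $d$ satisfies $\dim\Sel(A^d)-2g\le h(h-1)/2+2=2g^2-g+2$.

Put $T=S\cup R(d)$. For $v\in T$, take $x_v=1$, and take $z_v\in dK_v^{\times2}$ so small that $L_i(x_v,z_v)$ is a square for all $i<n$. Each $\mathfrak{a}_i$ is then a principal ideal times a square. Lemma \ref{lPrimes} gives $d'=\prod_ib_i'$ agreeing with $d$ on $T$, and $\rk J^{d'}(K)\ge1$ by \eqref{ePos}.

The classes in $\Sel(A^{d'})$ with zero residue at all the $b_i'$ lie in $\Sel(A^d)$. Therefore
$$\rk J^{d'}(K)=\rk A^{d'}(K)\le(2g^2-g+2)+2g(2g+2)=6g^2+3g+2.\qedhere$$
\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.
\bibitem{BM} A. Bartel and A. Morgan, \emph{Hasse principle in twist families and distributions of $2$-Selmer groups}, arXiv:2508.14026.
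\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov and P. Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one whose Jacobians have rational $2$-division points}, Invent. Math. 134 (1998).
\bibitem{DD1} T. Dokchitser and V. Dokchitser, \emph{Elliptic curves with all quadratic twists of positive rank}, Acta Arith. 137 (2009).
\bibitem{DD2} T. Dokchitser and V. Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. reine angew. Math. 658 (2011).
\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem, II}, Invent. Math. 118 (1994).
\bibitem{Kai} W. Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.
\bibitem{KMR} Z. Klagsbrun, B. Mazur and K. Rubin, \emph{A Markov model for Selmer ranks in families of twists}, Compos. Math. 150 (2014).
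\bibitem{KM} P. Koymans and A. Morgan, \emph{Constructing Jacobians of rank $1$}, arXiv:2509.24937.
\bibitem{KP} P. Koymans and C. Pagano, \emph{Elliptic curves of rank one over number fields}, arXiv:2505.16910.
\bibitem{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010).
\bibitem{Mil} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.
\bibitem{Mor} A. Morgan, \emph{Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number Theory 13 (2019).
\bibitem{Smi} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.
\bibitem{SD} P. Swinnerton-Dyer, \emph{The effect of twisting on the $2$-Selmer group}, Math. Proc. Cambridge Philos. Soc. 145 (2008).
\bibitem{Yu} M. Yu, \emph{Selmer ranks of twists of hyperelliptic curves and superelliptic curves}, arXiv:1511.07511.
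\bibitem{Z1} D. Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.
\bibitem{Z2} D. Zywina, \emph{On the infinitude of elliptic curves over a number field with prescribed small rank}, arXiv:2602.10865.
\end{thebibliography}
\end{document}
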